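\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\B}{\mathbb B}
\newcommand{\cO}{\mathcal O}

\title[Links and linear growth]{Links of singularities and linear growth of wrapped Floer cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
McLean proved that wrapped Floer cohomology has growth rate at most $n$ in any Liouville filling of the link of an $n$-dimensional isolated singularity. We lower this bound to $1$ when the wrapped Floer algebra is graded, Noetherian and finite dimensional in degree zero. We also show that, with no condition on the algebra, the value $n$ is attained in every dimension.

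It follows that if the unit cotangent bundle of a closed manifold $Q$ is the link of an isolated singularity, then $\pi_1(Q)$ is finite and the universal cover of $Q$ has the integral cohomology ring of a compact rank one symmetric space. All of these rings occur.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A small sphere around an isolated singular point of a complex variety cuts out a contact manifold, the \emph{link} of the singularity. All links in this paper are connected and come from singularities of complex dimension $n\geq2$. We study the following question: for which closed manifolds $Q$ is the unit cotangent bundle $S^*Q$ contactomorphic to a link?

McLean \cite{M18} showed that the homology of the based loop space of such a $Q$ grows polynomially. In particular $Q$ is rationally elliptic if it is simply connected. This still allows tori, products of spheres, compact Lie groups and many other manifolds. Our first result leaves only manifolds modelled on the simply connected compact rank one symmetric spaces (CROSSes) $S^n$, $\C P^k$, $\mathbb HP^k$ and $\mathbb OP^2$.

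\begin{theorem}\label{thm:show}
Let $Q$ be a closed connected manifold of dimension $n\geq2$.
\begin{enumerate}
\item If $S^*Q$ is contactomorphic to a link, then $\pi_1(Q)$ is finite and the universal cover of $Q$ has the integral cohomology ring of a CROSS.
\item If $Q$ is the quotient of a CROSS by a finite group of isometries acting freely, then $S^*Q$ is contactomorphic to a link.
\end{enumerate}
\end{theorem}

Part (2) is elementary, and is included to show that the list of rings in part (1) cannot be shortened.

We now state the main theorem. Let $L_1,L_2$ be admissible Lagrangians in the completion of a Liouville domain $M$, and fix a field $\K$. Let $a_\lambda$ be the dimension of the subspace of the wrapped Floer cohomology $HW^*(L_1,L_2)$ coming from Hamiltonians of slope less than $\lambda$. The \emph{growth rate} is
\[\Gamma(L_1,L_2;\K):=\limsup_{\lambda\to\infty}\frac{\log a_\lambda}{\log\lambda}.\]
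The main theorem of \cite{M18} states that $\Gamma(L_1,L_2;\K)\leq n$ for transverse $L_1,L_2$, provided $\partial M$ is a link or the completion of $M$ is a smooth affine variety. For affine varieties the example $T^*T^n=(\C^*)^n$ shows that this is optimal. For links we prove the following. Noetherian will always mean left and right Noetherian.

\begin{maintheorem}\label{thm:main}
Let $M$ be a $2n$-dimensional Liouville domain whose boundary is contactomorphic to a link, let $L_1,L_2$ be admissible Lagrangians, and let $\K$ be any field.
\begin{enumerate}
\item Suppose $L_1$ and $L_2$ are graded. Every graded Noetherian subalgebra $A\subset HW^*(L_1,L_1)$ with $\dim A^0<\infty$ satisfies $\sup_j\dim A^j<\infty$. If $HW^*(L_1,L_2)$ is a finitely generated module over such an $A$, then $a_\lambda=O(\lambda)$, and so
\[\Gamma(L_1,L_2;\K)\leq1.\]
Moreover, two commuting homogeneous elements of $HW^*(L_1,L_1)$, not both of degree zero, are always algebraically dependent.
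\item In general, $a_\lambda=O(\lambda^n)$.
\item For every $n\geq2$ there is such an $M$, with disjoint graded $L_1,L_2$, for which $\liminf a_\lambda/\lambda^n>0$ over every field.
\end{enumerate}
\end{maintheorem}

Part (2) is a slight sharpening of McLean's bound. Part (3) shows that the exponent $n$ cannot be lowered unconditionally, so some hypothesis is needed in part (1). Part (1) fails for affine varieties: a cotangent fiber in $T^*(S^2\times S^2)$, which is a product of affine quadrics, has growth rate $2$ and a Noetherian wrapped Floer algebra. A sketch of the proof is given in Section \ref{sec:sketch}.

As in \cite{M18}, let $\Gamma(Q;\K)$ be the polynomial growth rate in $\lambda$ of the subspace of $H_*(\Omega Q;\K)$ carried by based loops of length at most $\lambda$. McLean's bound is $\Gamma(Q;\K)\leq\dim Q$.

\begin{corollary}\label{cor:main}
Let $Q$ be closed and connected, and suppose $S^*Q$ is contactomorphic to a link. Then $\pi_1(Q)$ is finite, and for every field $\K$ the Betti numbers of $\Omega Q$ over $\K$ are bounded. In particular $\Gamma(Q;\K)\leq1$.
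\end{corollary}

This corollary and Theorem \ref{thm:show} are proved in Subsection \ref{sec:cor}. Here are some consequences.
\begin{enumerate}
\item In dimensions $2$ and $3$, $S^*Q$ is a link if and only if $Q$ has a metric of constant positive curvature. In dimension $3$ this uses Perelman's theorem.
\item If $S^*Q$ is a link and $Q$ is simply connected of dimension $4$ or $5$, then $Q$ is homeomorphic to $S^4$ or $\C P^2$, or diffeomorphic to $S^5$. This removes six of the nine manifolds listed in \cite[Theorem 1.1]{M18}.
\item If $Q$ is a product of two closed manifolds of positive dimension, then $S^*Q$ is not a link.
\end{enumerate}

The conclusion of Theorem \ref{thm:show}(1) is that of the Bott--Samelson theorem. Frauenfelder, Labrousse and Schlenk \cite{FLS} obtained it when $S^*Q$ has a periodic Reeb flow, or more generally a positive loop of Legendrian fibers, and we follow them in passing from loop space homology to the cohomology ring. Their theorem covers weighted homogeneous singularities. A general link has no periodic Reeb flow, as Main Theorem \ref{thm:main}(3) shows. The classical obstructions to being a link concern rational cup products (see \cite{PP}), and they vanish for $S^*(S^2\times S^2)$.

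We take the local torus actions on a link from \cite{M16,M18,FMZ}. The product on wrapped Floer cohomology was used to study growth by Alves and Meiwes \cite{AM}, and the Crofton argument for part (2) is adapted from \cite{CGG,Fe}. The domains in part (3) are two-fold quotients of domains of the kind constructed by Geiges and Mitsumatsu for $n=2$, and by Massot, Niederkr\"uger and Wendl \cite{MNW} in general. For $n=2$, the Floer cohomology of those domains was computed in \cite{CLMM}, and their boundaries were described as links of cusps in \cite{Ka}. The new ingredients are Theorem \ref{thm:bump} and the way it is iterated in Section \ref{sec:concave}.

Two questions remain open. We do not know whether part (1) of the main theorem holds with ``finitely generated'' in place of ``Noetherian'', or without a grading. We also do not decide which manifolds with the cohomology ring of a CROSS, such as exotic spheres, have a link as their unit cotangent bundle.

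\section{Basic Definitions and Properties}

\subsection{Liouville Domains and Floer Cohomology}

Let $(M,\theta)$ be a Liouville domain with completion $\widehat M$ and contact boundary $Y$. An \textbf{admissible Lagrangian} is an oriented, spin, exact Lagrangian $L\subset\widehat M$ which near infinity is the cone over a Legendrian $\Lambda\subset Y$. We also allow signs to be twisted by a background class in $H^2(M;\Z/2)$, with $L$ relatively spin. We call $L$ \textbf{graded} if it is graded with respect to a fixed trivialization of the square of the canonical bundle.

Choose a contact form $\alpha$ on $Y$. A smooth function $G$ on $Y$ generates a contact flow $\psi^G_t$. It also defines a function on the end of $\widehat M$ which is homogeneous of degree one, and we write $\phi^G_t$ for the Hamiltonian flow of an extension of this function to $\widehat M$. We say that $G$ and $G'$ \textbf{commute} if the homogeneous functions Poisson commute. In this case $\psi_t^{G+G'}=\psi_t^G\psi_t^{G'}$.

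If $\Lambda_1\cap\Lambda_2=\emptyset$, the Floer cohomology $HF^*(L_1,L_2)$ is defined and finite dimensional. It is unchanged by exact isotopies during which the Legendrians stay disjoint. Isotopies that are positive at infinity induce continuation maps, and $HW^*(L_1,L_2)$ is the direct limit of $HF^*(\phi_1^GL_1,L_2)$ over regular $G>0$. Here $G$ is \textbf{regular} if $\psi_1^G(\Lambda_1)\cap\Lambda_2=\emptyset$. We refer to \cite{AbS} and \cite[Section 3]{GPS} for these constructions. Regularity is an open condition, and for every smooth $G>0$ the function $tG$ is regular for a dense set of $t>0$.

\begin{defn}
For a continuous function $G>0$ on $Y$, let $F_G(L_1,L_2)\subset HW^*(L_1,L_2)$ be the union of the images of $HF^*(\phi_1^{G'}L_1,L_2)$ over all smooth regular $G'$ with $0<G'<G$.
\end{defn}

If $G$ is smooth and regular, then $F_G$ is the image of $HF^*(\phi^G_1L_1,L_2)$. We have $a_\lambda=\dim F_\lambda$, where $\lambda$ denotes a constant function. Any two positive functions on $Y$ have bounded ratio, so the order of growth of $a_\lambda$ can be computed from $F_{\lambda K}$ for any $K>0$.

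\subsection{Properties of Floer Cohomology}

We use Floer theory only through the following standard properties. The \textbf{trace} of $\Lambda$ under $G$ is the map $[0,1]\times\Lambda\to Y$, $(t,y)\mapsto\psi_t^G(y)$. The points at which the trace of $\Lambda_1$ meets $\Lambda_2$ are called \textbf{chords}.

\begin{enumerate}[label=(HF\arabic*)]
\item\label{hf:mono} The spaces $F_G$ are finite dimensional, increase with $G$, and exhaust $HW^*(L_1,L_2)$.
\item\label{hf:prod} There is an associative unital product. If $G,G'>0$ are smooth and commute, then
\[F_G(L_1,L_2)\cdot F_{G'}(L_2,L_3)\subset F_{G+G'}(L_1,L_3).\]
\item\label{hf:chord} Suppose $\Lambda_1\cap\Lambda_2=\emptyset$, that $G>0$ is regular, and that the trace of $\Lambda_1$ under $G$ is transverse to $\Lambda_2$. Then $HF^*(\phi_1^GL_1,L_2)$ is computed by a complex having a subcomplex that computes $HF^*(L_1,L_2)$, with quotient generated by the chords. In particular the image of $HF^*(L_1,L_2)$ in $F_G$ has codimension at most the number of chords. All complexes and continuation maps split over the components of the space of paths from $L_1$ to $L_2$.
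\item\label{hf:unit} If $L'=\phi_1^fL$ and $|f|<G$, then $F_G(L,L')$ contains an invertible element. In the graded case it has degree zero.
\item\label{hf:deg} If $L_1,L_2$ are graded, then each $F_G$ is a graded subspace. There is a constant $C$ such that $F_\lambda$ lies in the degrees $j$ with $|j|\leq C(\lambda+1)$.
\item\label{hf:loop} Let $Q$ be closed and oriented, and give $T^*Q$ the background class $w_2(Q)$. The fibers are graded, and $HW^{-*}(T_q^*Q,T_{q'}^*Q)$ is isomorphic to the homology of the space of paths from $q$ to $q'$, compatibly with components. For $q=q'$ this is a ring isomorphism, and classes carried by loops of length at most $\lambda$ lie in $F_{C(\lambda+1)}$ for a constant $C$.
\end{enumerate}

Properties \ref{hf:mono} and \ref{hf:unit} come from the isotopy $s\mapsto\phi^G_s\phi^f_{1-s}L$, which is positive when $f<G$. In \ref{hf:prod}, the product of $a\in HF^*(\phi_1^GL_1,L_2)$ and $b\in HF^*(\phi_1^{G'}L_2,L_3)$ is represented by the triangle product $\phi_1^{G'}(a)\cdot b\in HF^*(\phi_1^{G'}\phi_1^GL_1,L_3)$. Property \ref{hf:chord} is the action filtration for the contact form $\alpha/G$. Property \ref{hf:deg} holds because a Hamiltonian flow that is homogeneous at infinity changes the phase of a Lagrangian at a bounded rate. Property \ref{hf:loop} is due to Abbondandolo and Schwarz \cite{AS06,AS10} and Abouzaid \cite{Ab}.

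We also fix a family of perturbations. Choose functions $f_1,\dots,f_s$ on $Y$ whose contact vector fields span every tangent space. For $b$ in a small ball $\B\subset\R^s$, let $g_b$ be the time one flow of $\sum b_jf_j$, acting on $Y$ or on $\widehat M$. For any Legendrian $\Lambda$, the map $\B\times\Lambda\to Y$, $(b,y)\mapsto g_b(y)$, is a submersion. By Sard's theorem, $g_b\Lambda$ is transverse to any given smooth map into $Y$ for almost every $b$. In particular it almost always misses a given Legendrian.

\subsection{Proof of Corollary \ref{cor:main} and Theorem \ref{thm:show}}\label{sec:cor}

Besides the main theorem we need the following fact, which is proved in Subsection \ref{sec:links}.

\begin{prop}\label{prop:oneform}
On a link $Y$ there is a function $K>0$ with the following property. For every closed $1$-form $\beta$ on $Y$, the integrals of $\beta$ over all finite trajectories of $\psi^K$ are uniformly bounded.
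\end{prop}

We also use that the link of an isolated singularity $(X,0)$ can be computed from the level sets of $\sum|f_k|^2$, for any holomorphic map $(f_k)$ that vanishes only at $0$ and immerses $X\setminus0$ \cite[Section 3]{CNP}. By the Grauert--Remmert theorem, a finite connected cover of $X\setminus0$ extends to a normal isolated singularity, which is algebraic by Artin's theorem. Pulling back the $f_k$, we see that a finite connected cover of a link is a link.

\begin{proof}[Proof of Corollary \ref{cor:main}]
By the last remark we may replace $Q$ by a finite cover, so we assume that it is oriented. Since $H_0(\Omega Q;\K)=\K[\pi_1Q]$, property \ref{hf:loop} and Main Theorem \ref{thm:main}(2) show that $\pi_1(Q)$ has polynomial growth. It is therefore virtually nilpotent \cite{Gr81}.

Suppose $\pi_1(Q)$ is infinite. After passing to another finite cover, $Q$ has a closed $1$-form $\beta$ which is not exact. Let $q\neq q'$, and let $K$ be given by Proposition \ref{prop:oneform}. By \ref{hf:loop}, every homotopy class of paths from $q$ to $q'$ supports a nonzero summand of $HW^*(T^*_qQ,T^*_{q'}Q)$. By \ref{hf:chord}, every such class then contains the projection of a trajectory of $\psi^K$. The integrals of $\beta$ over these classes are unbounded, which is a contradiction.

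Hence $\pi_1(Q)$ is finite, and we may assume that $Q$ is simply connected. Let $A=H_*(\Omega Q;\mathbb F_p)$. By \cite{Gr78}, classes of degree $j>0$ are carried by loops of length $O(j)$. So \ref{hf:loop} and Main Theorem \ref{thm:main}(2) give $\sum_{j\leq k}\dim A_j=O(k^n)$. The Hopf algebra $A$ has finite depth \cite{FHLT}. A connected cocommutative graded Hopf algebra of finite depth and polynomial growth is left Noetherian \cite{FHT}, and the antipode shows that it is right Noetherian as well. Main Theorem \ref{thm:main}(1), applied to a cotangent fiber, now shows that the numbers $\dim A_j$ are bounded. The same follows for every field by universal coefficients.

Finally, approximation by broken geodesics shows that loops of length at most $\lambda$ carry homology only in degrees $O(\lambda)$. Hence $\Gamma(Q;\K)\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:show}]
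(1) If the mod $p$ cohomology ring of a simply connected finite complex needs at least two generators, then the mod $p$ Betti numbers of its loop space are unbounded \cite{McC}. So by Corollary \ref{cor:main}, the ring $H^*(\widetilde Q;\mathbb F_p)$ has one generator for every $p$. The generator has degree at least $2$, so there are no classes in consecutive degrees and $H^*(\widetilde Q;\Z)$ is torsion free. It follows that this ring is a truncated polynomial ring. Such a cohomology ring is that of a CROSS; see \cite[Section 2]{FLS}.

(2) Let $Q_0$ be a CROSS. The geodesic flow is a free circle action on $S^*Q_0$, and the identity component of the isometry group acts transitively on $S^*Q_0$. The space of oriented geodesics is therefore a coadjoint orbit, and so has a unique invariant complex structure compatible with its symplectic form. The contact manifold $S^*Q_0$ is the unit circle bundle of a negative line bundle over this projective manifold. Contracting the zero section gives an isolated singularity with link $S^*Q_0$. By uniqueness of the complex structure, every isometry of $Q_0$ acts holomorphically on this singularity. A finite group $\Pi$ of isometries acting freely on $Q_0$ acts freely away from the vertex. The quotient singularity has link $S^*(Q_0/\Pi)$ by \cite[Section 3]{CNP}.
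\end{proof}

\section{Sketch of the Proof of Main Theorem \ref{thm:main}}\label{sec:sketch}

We describe the proof of part (1), assuming for simplicity that $HW^*(L,L)$ contains a polynomial ring $B$ on two generators of positive degree. For a Hamiltonian $G$, let $\tau(G)$ be the infimum of $\lambda/\deg z$ over nonconstant homogeneous $z\in B\cap F_{\lambda G}$. This number is positive, and $\tau(tG)=\tau(G)/t$. We reach a contradiction in three steps.

\medskip
\textbf{Step 1} (Section \ref{sec:bounds}). Let $P$ be a bump function supported in a region where the flow of $K$ is periodic. Passing from $\lambda K$ to $\lambda K+P$ creates a number of chords that does not depend on $\lambda$. So if $z\in F_{K+P}$, then multiplication by $z$ sends $F_{\lambda K}$ into $F_{(\lambda+1)K}$ after a bounded number of linear conditions are imposed. Multiplying by $z^k$ costs $O(k)$ conditions. Because $B$ grows faster than linearly, these can be met by a nonzero $w\in B\cap F_{\epsilon kK}$, as in Siegel's lemma. Then $z^kw\in F_{(1+\epsilon)kK}$, and we conclude that $\tau(K+P)=\tau(K)$.

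\medskip
\textbf{Step 2} (Section \ref{sec:concave}). Suppose that $m=\min(h_1,\dots,h_l)$, where the $h_i$ commute and $h_i$ has periodic flow wherever it is close to the minimum. Replace $h_1$ by $\sigma h_1$, with $\sigma$ slightly less than $1$. The minimum changes only where the new minimum is $\sigma h_1$, and there its flow is periodic. By Step 1, $\tau$ does not change. Doing this for each $h_i$ in turn gives $\tau(\sigma m)=\tau(m)$, which is absurd.

\medskip
\textbf{Step 3} (Section \ref{sec:proof}). Links carry such functions, one for each exceptional divisor of a resolution.

\medskip
The boundary of an affine variety carries similar functions, but with a maximum in place of the minimum. Lowering one term of a maximum exposes the other terms, and Step 2 breaks down.

\section{Bounds for Graded Subalgebras of Wrapped Floer Cohomology}\label{sec:bounds}

In this section $M$ is any Liouville domain and $L$ is a graded admissible Lagrangian. We write $F_G$ for $F_G(L,L)$.

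\begin{defn}
A graded algebra or module $B$ is \textbf{bounded} if $\sup_j\dim B^j<\infty$. A \textbf{large domain} is a graded algebra, not necessarily unital, which has no zero divisors, is not bounded, and is not concentrated in degree zero. A large domain \textbf{in} $HW^*(L,L)$ is one of the form $B=\widetilde B/J$, where $\widetilde B\subset HW^*(L,L)$ is a graded subalgebra and $J\subset\widetilde B$ is a graded ideal.
\end{defn}

Fix such a $B$. Reversing the sign of the grading if necessary, we assume that $B$ has a nonzero element of positive degree. For continuous $G>0$ define
\[\tau(G):=\inf\Big\{\frac{\lambda}{\deg z}\ :\ z\in(\widetilde B\setminus J)\cap F_{\lambda G}\text{ homogeneous},\ \deg z>0\Big\}.\]
By \ref{hf:mono}, $\tau(G)$ is finite and
\begin{equation}\label{eq:tau}
\tau(tG)=\tau(G)/t,\qquad \tau(G)\geq\tau(G')\ \text{ if }G\leq G'.
\end{equation}
Also $\tau(G)>0$. Indeed, if $z\in F_\lambda$ then $z^k\in F_{k\lambda}$ by \ref{hf:prod}, and $z^k\neq0$ if $z\notin J$. So \ref{hf:deg} gives $\deg z\leq C\lambda$.

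The main result of this section is the following.

\begin{theorem}\label{thm:bump}
Let $K>0$ and $P\geq0$ be commuting smooth functions on $Y$. Suppose there are $p>0$ and an open set $O$ containing the support of $P$ such that $\psi_p^K$ is the identity on $O$. Then $\tau(K+P)=\tau(K)$.
\end{theorem}

The geometric input is a count of chords.

\begin{lemma}\label{lem:codim}
For $K,P,p$ as in Theorem \ref{thm:bump}, there are a Lagrangian $L'=g_bL$ and an integer $N$ such that
\[\dim\big(F_{\lambda K+P}(L,L')\big/F_{\lambda K}(L,L')\big)\leq N\]
for every positive multiple $\lambda$ of $p$.
\end{lemma}

\begin{proof}
Write $\Lambda_\lambda=\psi_\lambda^K(\Lambda)$. Choose $b$ so that $\Lambda'=g_b\Lambda$ is transverse to the trace of $\Lambda$ under $P$, and is disjoint from $\Lambda_\lambda$ and $\psi_1^P(\Lambda_\lambda)$ for all $\lambda\in p\Z$. These are countably many conditions, and each holds for almost every $b$. Let $N$ be the number of points at which the trace of $\Lambda$ under $P$ meets $\Lambda'$.

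Fix a positive multiple $\lambda$ of $p$. Then $\Lambda_\lambda\cap O=\Lambda\cap O$. The points of $\Lambda_\lambda\setminus O$ are fixed by the flow of $P$ and do not lie on $\Lambda'$. Hence the trace of $\Lambda_\lambda$ under $P$ meets $\Lambda'$ transversally in at most $N$ points, none of them at time $0$ or $1$. The same is then true of its trace under the positive function $P+\eta K$, for small $\eta>0$ depending on $\lambda$.

Apply \ref{hf:chord} to the pair $(\phi_\lambda^KL,L')$ and the function $P+\eta K$. Since $K$ and $P$ commute, it shows that $F_{\lambda K}(L,L')$ has codimension at most $N$ in $F_{\lambda K+P+\eta K}(L,L')$. The latter space contains $F_{\lambda K+P}(L,L')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bump}]
By \eqref{eq:tau} it suffices to show that $\tau(K)\leq\tau(K+P)$. Let $z\in\widetilde B\setminus J$ be homogeneous of degree $d>0$, with $z\in F_{\mu(K+P)}$. We must prove that $\tau(K)\leq\mu/d$. Replacing $z$ by a high power and rounding up changes $\mu/d$ arbitrarily little. So we may assume that $\mu$ is a multiple of $p$.

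Let $L'$ and $N$ be given by Lemma \ref{lem:codim} for the functions $K$ and $\mu P$. Let $u\in HW^0(L,L')$ be invertible, as in \ref{hf:unit}, and put
\[F'_G:=\{a\in HW^*(L,L):au\in F_G(L,L')\}.\]
These are graded subspaces. Choose a multiple $c$ of $p$ such that $z$ and $u^{-1}$ lie in the respective spaces $F_{cK}$. By \ref{hf:prod},
\begin{equation}\label{eq:shift}
zF'_{\lambda K}\subset F'_{(\lambda+c)K},\qquad F'_{\lambda K}\subset F_{(\lambda+c)K},\qquad zF'_{\lambda K}\subset F'_{(\lambda+\mu)K+\mu P}.
\end{equation}

Fix an integer $r\geq1$. Since $B$ is not bounded, there are a degree $e$ and a finite dimensional subspace $V\subset\widetilde B^e$ with $V\cap J=0$ and $\dim V>rN$. Choose a multiple $c'$ of $p$ with $V\subset F'_{c'K}$. For $k\geq1$ put
\[W_0:=V\oplus zV\oplus\dots\oplus z^{k-1}V,\qquad\lambda_j:=c'+kc+j\mu.\]
The summands have different degrees and $B$ has no zero divisors, so $W_0\cap J=0$ and $\dim W_0>krN$. Also $W_0\subset F'_{\lambda_0K}$ by \eqref{eq:shift}. Define inductively
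\[W_{j+1}:=\{w\in W_j:z^{j+1}w\in F'_{\lambda_{j+1}K}\}.\]
These are graded subspaces. The last inclusion in \eqref{eq:shift} gives $z^{j+1}W_j\subset F'_{\lambda_{j+1}K+\mu P}$. Since $\lambda_{j+1}$ is a multiple of $p$, Lemma \ref{lem:codim} shows that $W_{j+1}$ has codimension at most $N$ in $W_j$.

Therefore $W_{kr}$ contains a nonzero homogeneous element $w$. The element $z^{kr}w$ lies in $\widetilde B\setminus J$, has degree at least $krd+e$, and belongs to $F_{(\lambda_{kr}+c)K}$. For large $k$ this gives
\[\tau(K)\leq\frac{c+c'+kc+kr\mu}{krd+e}.\]
Letting $k\to\infty$, we get $\tau(K)\leq\mu/d+c/(rd)$. The constant $c$ does not depend on $r$, so letting $r\to\infty$ finishes the proof.
\end{proof}

The next lemma produces large domains. Its proof uses standard arguments from the theory of prime Noetherian rings.

\begin{lemma}\label{lem:noeth}
Let $A$ be a $\Z$-graded Noetherian algebra with $\dim A^0<\infty$ which is not bounded. Then some graded subalgebra of a graded quotient of $A$ is a large domain.
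\end{lemma}

\begin{proof}
Divide $A$ by a graded ideal that is maximal among those with unbounded quotient. We may then assume that $A/I$ is bounded for every nonzero graded ideal $I$. If $I,I'$ are nonzero graded ideals, then $II'\neq0$. Otherwise $I$ would be a finitely generated right module over $A/I'$, so $I$ and $A/I$ would both be bounded. In particular $aAa\neq0$ for every nonzero homogeneous $a$.

Write $r(a)$ for the right annihilator of $a$. Choose a nonzero homogeneous $u$ with $r(u)$ maximal. Then $r(au)=r(u)$ whenever $a$ is homogeneous and $au\neq0$. Choose a homogeneous $a$ with $uau\neq0$, and put $v=au$. Then $r(v)=r(u)$ and $v\notin r(u)$, so $v^2\neq0$ and $r(v^2)=r(v)$.

Let $B=vAv$. Suppose that $b=vyv$ and $b'=vy'v$ are homogeneous, with $b\neq0$ and $bb'=0$. Then $b'\in r(b)=r(v)$. Hence $y'v\in r(v^2)=r(v)$, which says that $b'=0$. Taking top degree components, we see that $B$ has no zero divisors.

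The ideal $I=AvA$ is generated as a left ideal by finitely many homogeneous elements $va_i$, and as a right ideal by finitely many homogeneous elements $a'_jv$. If $y$ is homogeneous and $va_iya_j'v=0$ for all $i,j$, then $IyI=0$ and so $y=0$. Thus $A$ embeds, as a graded vector space, in a finite sum of shifted copies of $B$. So $B$ is not bounded. Since $\dim B^0<\infty$, it is not concentrated in degree zero.
\end{proof}

\section{Growth Rates and Concave Systems}\label{sec:concave}

\begin{defn}
A \textbf{concave system} on a closed contact manifold $Y$ consists of a contact form $\alpha$ and smooth positive functions $h_1,\dots,h_l$ with the following properties.
\begin{enumerate}[label=(CS\arabic*)]
\item\label{cs:comm} Each $h_i$ is invariant under the Reeb flow and under the flow of every $h_j$.
\item\label{cs:per} For each $i$ there is $p_i>0$ such that $\psi^{h_i}_{p_i}$ is the identity on $Y_i:=\{h_i<1\}$.
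\item\label{cs:cover} The sets $Y_i$ cover $Y$.
\end{enumerate}
\end{defn}

Replacing $\alpha$ by $-\alpha$ reverses all of these flows, so the coorientation of $Y$ plays no role. Write $h=(h_1,\dots,h_l)$, let $R$ be the Reeb vector field, and let $X_G$ be the contact vector field of $G$. For a smooth function $k$ on $(0,\infty)^l$,
\begin{equation}\label{eq:field}
X_{k\circ h}=(k\circ h)R+\sum_i(\partial_ik\circ h)(X_{h_i}-h_iR).
\end{equation}
Hence all smooth functions of $h$ commute, and their flows preserve $h$. By \ref{cs:cover} we can fix $\sigma$ with
\[\max_Y\ \min_ih_i<\sigma<1.\]

This section proves the following theorem.

\begin{theorem}\label{thm:concave}
Let $M$ be a $2n$-dimensional Liouville domain whose boundary admits a concave system.
\begin{enumerate}
\item If $L$ is graded, there is no large domain in $HW^*(L,L)$.
\item For all admissible $L_1,L_2$ we have $a_\lambda=O(\lambda^n)$.
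\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:concave}(1)]
Suppose there is a large domain, and let $\tau$ be the associated function. For $0\leq j\leq l$ define
\[m_j(x):=\min(\sigma x_1,\dots,\sigma x_j,x_{j+1},\dots,x_l),\qquad x\in(0,\infty)^l.\]
We also write $m_j$ for $m_j\circ h$. We claim that $\tau(m_j)\leq\tau(m_{j-1})$ for $1\leq j\leq l$. Since $m_l=\sigma m_0$, the claim and \eqref{eq:tau} give $\tau(m_0)/\sigma\leq\tau(m_0)$. This is impossible because $0<\tau(m_0)<\infty$.

To prove the claim, fix $\epsilon>0$. On the open set $U=\{m_j<m_{j-1}\}\subset(0,\infty)^l$ we have $m_j=\sigma x_j$. The set
\[S:=h(Y)\cap\{m_{j-1}\geq(1+\epsilon)m_j\}\]
is a compact subset of $U$. Choose an open neighborhood $U'$ of $S$ with compact closure in $U$. Using a partition of unity, choose smooth functions $k$ and $q$ such that
\begin{itemize}
\item $m_j\leq k\leq(1+\epsilon)m_j$ everywhere, and $k=\sigma x_j$ on $U'$;
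\item $q\geq0$ is supported in $U'$, and $q\geq m_{j-1}$ on $S$.
\end{itemize}
Put $K=(1+\epsilon)k\circ h$, $P=q\circ h$ and $O=h^{-1}(U')$. Then on $Y$ we have
\[m_{j-1}\leq K+P,\qquad K\leq(1+\epsilon)^2m_j.\]
On $O$ we have $\sigma h_j=m_j\leq m_0<\sigma$, so $O\subset Y_j$. The open set $O$ is invariant under the flow of $K$, and there $K$ is a constant multiple of $h_j$. By \ref{cs:per}, the hypotheses of Theorem \ref{thm:bump} hold. Therefore
\[\tau(m_{j-1})\geq\tau(K+P)=\tau(K)\geq(1+\epsilon)^{-2}\tau(m_j).\]
Letting $\epsilon\to0$ proves the claim.
\end{proof}

For part (2) we smooth the minimum. Let
\[k(x)=\int\min_i(s_ix_i)\,\varphi(s)\,ds,\]
where $\varphi\geq0$ is a bump function supported very near $(1,\dots,1)$. Then $k$ is smooth, positive and homogeneous of degree one, and $\partial_ik(x)=0$ whenever $x_i\geq\sigma^{-1}\min_jx_j$. Put $K=k\circ h$ and $c_i=\partial_ik\circ h$. The support of $c_i$ lies in $Y_i$. By \eqref{eq:field} and Euler's identity, $X_K=\sum c_iX_{h_i}$. The $c_i$ are invariant under all of these flows, so
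\begin{equation}\label{eq:flow}
\psi_t^K(y)=\psi^{h_1}_{tc_1(y)}\circ\dots\circ\psi^{h_l}_{tc_l(y)}(y).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:concave}(2)]
Near a point $y_0$, only the indices in $I=\{i:y_0\in Y_i\}$ contribute to \eqref{eq:flow}. On the invariant open set $\bigcap_{i\in I}Y_i$, the corresponding action of $\R^I$ factors through a compact torus, so the action map has bounded derivative. Hence $\|D\psi_t^K\|\leq C(1+t)$ for $t\geq0$. Since $\dim\Lambda_1=n-1$, the trace of $\Lambda_1$ under $\lambda K$ has $n$-dimensional volume $O(\lambda^n)$, counted with multiplicity.

By \ref{hf:prod} and \ref{hf:unit}, perturbing $L_2$ only shifts the filtration $F_{\lambda K}$ by a constant. So, after shrinking $\B$, we may assume that $\Lambda_1\cap g_b\Lambda_2=\emptyset$ and $|\sum b_jf_j|<K$ for all $b\in\B$. Let $N_b$ be the number of points at which the trace of $\Lambda_1$ under $(\lambda+1)K$ meets $g_b\Lambda_2$. For almost every $b$, properties \ref{hf:prod}--\ref{hf:unit} give
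\[\dim F_{\lambda K}(L_1,L_2)\leq\dim F_{(\lambda+1)K}(L_1,g_bL_2)\leq\dim HF^*(L_1,L_2)+N_b.\]
Because $\B\times\Lambda_2\to Y$ is a submersion, the Crofton inequality \cite[Lemma 5.3]{CGG} bounds $\int_\B N_b\,db$ by a constant times the volume of the trace. Integrating over $\B$ proves the result.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Proof of the Upper Bounds}\label{sec:links}

\begin{prop}\label{prop:link}
Every link $Y$ admits a concave system in which the orbits of $\psi^{h_i}$ in $Y_i$ represent torsion classes in $H_1(Y;\Z)$.
\end{prop}

We start from the symplectic model of a resolution given by \cite[Proposition 5.8, Corollary 5.11, Theorem 5.25]{M16} and \cite[Theorem 2.12]{FMZ}; compare the proof of \cite[Proposition 6.1]{M18}. There is a resolution with simple normal crossing exceptional divisor $E=\bigcup_{i=1}^lE_i$, a neighborhood $W$ of $E$ with a symplectic form $\omega$, and a primitive $\theta$ of $\omega$ on $W\setminus E$, with the following properties.

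\begin{enumerate}[label=(\alph*)]
\item Each $E_i$ has a disk bundle neighborhood $U_i$ with a Hamiltonian circle action of period one rotating the fibers. Its vector field $X_i$ satisfies $\iota_{X_i}\omega=-d\rho_i$, where $\rho_i:U_i\to[0,\epsilon)$ is proper and $\rho_i^{-1}(0)=E_i$. The set $U_i\cap U_j$ is invariant under both actions, and $X_i\rho_j=0$ there.
\item The integral of $\theta$ over an orbit of $X_i$ tends to a number $w_i>0$ as the orbit shrinks to a generic point of $E_i$. This is the wrapping number of $E_i$.
\item Let $\chi$ be smooth and nondecreasing, with $\chi(s)=s$ near $0$ and $\chi(s)=1$ for $s\geq\epsilon/4$. Put $f=\sum_i\log\chi(\rho_i)$, extending each term by zero. Let $g$ be any smooth function on $W\setminus E$ such that the Liouville vector field $Z$ of $\theta+dg$ satisfies $df(Z)>0$ near $E$. Then for all large $c$, the manifold $f^{-1}(-c)$ with the contact form $\theta+dg$ is contactomorphic to the link.
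\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:link}]
We first make $\theta$ invariant. Let $\gamma_t$ be the flow of $X_i$. The average of $\theta$ under this flow is $\theta+dg_i$, where
\[g_i=\int_0^1\int_0^t\gamma_s^*\big(\theta(X_i)-\rho_i\big)\,ds\,dt.\]
Replace $\theta$ by $\theta+d(\zeta(\rho_i)g_i)$, where $\zeta$ has compact support in $[0,\epsilon)$ and equals $1$ on $[0,\epsilon/2]$. Now $\theta$ is invariant under $X_i$ on $U_i'=\{0<\rho_i<\epsilon/2\}\setminus E$. If $\theta$ was invariant under $X_j$ on $U_j'$, then so are $g_i$ and $\rho_i$ on $U_j'\cap U_i$, and that invariance is retained. So we can do this for $i=1,\dots,l$ in turn.

By Cartan's formula, $\theta(X_i)-\rho_i$ is constant on $U_i'$, and by (b) the constant is $w_i$. The Liouville vector field therefore satisfies
\[d\rho_i(Z)=\theta(X_i)=\rho_i+w_i>0\quad\text{on }U_i'.\]
So $df(Z)>0$ near $E$. By (c) we may take $Y=f^{-1}(-c)$ and $\alpha=\theta|_Y$, for $c$ large.

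On $Y\cap U_i'$, the vector field $X_i$ is tangent to $Y$ and preserves $\alpha$. It is thus the contact vector field of $\rho_i+w_i$, and $R\rho_i=0$. Choose $1<b<b'$ with $w_i(b'-1)<\epsilon/2$ for all $i$. Let $\kappa$ be smooth and nondecreasing, with $\kappa(s)=s/b$ for $s\leq b$ and $\kappa$ constant for $s\geq b'$. Define
\[h_i:=\kappa(1+\rho_i/w_i),\]
extended by a constant to all of $Y$. At each point, $X_{h_i}$ is a linear combination of $R$ and $X_i$, and it is a multiple of $R$ outside $U_i'$. This gives \ref{cs:comm}. On $Y_i=\{\rho_i<w_i(b-1)\}$ we have $X_{h_i}=X_i/(bw_i)$, which gives \ref{cs:per}. The $Y_i$ cover $Y$ when $c$ is large, which gives \ref{cs:cover}.

The orbits in $Y_i$ are meridians of $E_i$. Let $W'=E\cup\{f\leq-c\}$, and consider the exact sequence
\[H_2(W';\Q)\to H_2(W',Y;\Q)\to H_1(Y;\Q).\]
The middle term has a basis of disks transverse to the $E_i$, whose boundaries are the meridians. The first map is given by intersection with the $E_i$. Since $n\geq2$, the negativity lemma \cite[Lemma 3.39]{KM} shows that no nonzero combination of the $E_i$ has degree zero on all curves in $E$. So the first map is onto, and the meridians vanish in $H_1(Y;\Q)$.
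\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:oneform}]
Use the concave system just constructed and the function $K$ in \eqref{eq:flow}. A finite trajectory of $\psi^K$ is homotopic, relative to its endpoints, to a concatenation of at most $l$ trajectories of the flows $\psi^{h_i}$, each lying in the corresponding $Y_i$. Each of these consists of full periods, over which $\beta$ integrates to zero, followed by a segment of duration less than $p_i$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{thm:main}(1) and (2)]
By Proposition \ref{prop:link}, Theorem \ref{thm:concave} applies to $M$. This gives part (2).

If the algebra $A$ in part (1) were not bounded, Lemma \ref{lem:noeth} would give a large domain in $HW^*(L_1,L_1)$, contrary to Theorem \ref{thm:concave}(1). So $A$ is bounded, and hence so is every finitely generated graded $A$-module. If $HW^*(L_1,L_2)$ is such a module, then $a_\lambda=O(\lambda)$ by \ref{hf:deg}.

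Finally, two algebraically independent commuting homogeneous elements, not both of degree zero, generate a polynomial ring which is a large domain. So no such pair exists.
\end{proof}

\subsection{Proof of the Lower Bound}

We now prove Main Theorem \ref{thm:main}(3). Fix $n\geq2$.

\medskip
\emph{The domain.} For a large integer $T$, consider the polynomial
\[1+x\prod_{j=1}^{n-1}(jT-x).\]
It has $n$ simple real roots, one negative and the others positive. It is irreducible over $\Z$: two proper factors would agree at the $n$ points $0,T,\dots,(n-1)T$, so they would be equal and the roots would not be simple. A root $u_0$ is a unit in the ring of integers $\cO$ of $\Q(u_0)$. Embed $\cO$ as a lattice in $\R^n$ by the real embeddings, ordered so that only the first coordinate of $u_0$ is negative.

Let $U$ be the group of units whose last $n-1$ coordinates are positive. Let $U^+$ be its subgroup of totally positive units, which has index two. Put
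\[\mathcal C=\{y\in\R^n:y_2,\dots,y_n>0\},\qquad\nu(y)=y_1\cdots y_n.\]
The group $U$ acts on $(\R^n/\cO)\times\mathcal C$ by $(x,y)\mapsto(ux,u^{-1}y)$, preserving $\theta=\sum y_j\,dx_j$ and $|\nu|$. By Dirichlet's unit theorem, it acts on $(\log y_2,\dots,\log y_n)$ as a full lattice of translations. So the action is free and proper, and $M:=\{|\nu|\leq1\}/U$ is compact. The Liouville vector field is $\sum y_j\partial_{y_j}$. Hence $M$ is a Liouville domain, and its completion is the whole quotient. Since $u_0$ changes the sign of $\nu$, the boundary is the connected manifold $\{\nu=1\}/U^+$.

\medskip
\emph{The boundary is a link.} Let $\mathfrak H$ be the upper half plane. On $\mathfrak H^n/(\cO\rtimes U^+)$, consider the strictly plurisubharmonic function $\varphi=-\sum\log\operatorname{Im}z_j$. Adding a point at $\varphi=-\infty$ gives a normal isolated singularity, the Hilbert modular cusp \cite[Chapter II]{vdG}. Under $z_j=x_j+\sqrt{-1}/y_j$, the boundary $\partial M$ becomes $\varphi^{-1}(0)$, and $\ker\theta$ becomes its field of complex tangencies. Scaling the $\operatorname{Im}z_j$ gives contactomorphisms between all level sets of $\varphi$.

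To compare these level sets with the link, take a projective toroidal resolution \cite{AMRT}. It has local coordinates $v_i=\exp(2\pi\sqrt{-1}\,\ell_i(z))$, where the $\ell_i$ are real linear forms and the hyperplanes $v_i=0$ are the exceptional divisors. Choose an exceptional divisor $D=\sum d_iE_i$, with all $d_i>0$, such that $-D$ is relatively very ample. We can then choose holomorphic functions $f_k$ which generate the ideal sheaf of $D$ and immerse the punctured germ. The function $\rho=\sum|f_k|^2$ computes the link, by \cite[Section 3]{CNP}. Locally it equals $\prod|v_i|^{2d_i}$ times a smooth positive function. The vector field
\[V=\sum_j\operatorname{Im}z_j\,\frac{\partial}{\partial\operatorname{Im}z_j}=\sum_i|v_i|\log|v_i|\,\frac{\partial}{\partial|v_i|}\]
is bounded in these coordinates. It satisfies $V\varphi=-n$ and $V\log\rho=2\sum d_i\log|v_i|+O(1)$, and the latter is negative near the cusp. So for large $c$ the sets
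\[\{(1-s)\varphi+s\log\rho=-c\},\qquad 0\leq s\leq1,\]
form a smooth family of compact strictly pseudoconvex hypersurfaces. By Gray's theorem, $\partial M$ is contactomorphic to the link.

\medskip
\emph{The Lagrangians.} Let $L_1$ and $L_2$ be the images of $\{1/3\}\times\mathcal C$ and $\{1/4\}\times\mathcal C$. The points $1/3$ and $1/4$ of $\R^n/\cO$ have finite $U$-orbits, and these orbits are disjoint because the points have different orders. So $L_1$ and $L_2$ are disjoint, properly embedded, conical Lagrangians. A unit fixing either point has norm congruent to $1$ modulo $3$ or $4$, and so lies in $U^+$. Hence each $L_i$ is diffeomorphic to $\R\times T^{n-1}$, and is admissible. Both are tangent to the Lagrangian distribution $\{dx=0\}$, so they are graded.

The universal cover of $\widehat M$ is $\R^n\times\mathcal C$, and the lifts of the $L_i$ are sheets $\{x\}\times\mathcal C$. On $\{|\nu|=1\}$, the Reeb flow for time $t$ translates $x$ by the vector $\xi$ with $\xi_j=t/(ny_j)$. The map $(t,y)\mapsto\xi$ is a diffeomorphism onto an open set, and $t=n|\xi_1\cdots\xi_n|^{1/n}$. Thus all Reeb chords from $L_1$ to $L_2$ are transverse, and at most one joins any two given sheets. Distinct chords therefore lie in distinct components of the path space. By \ref{hf:chord} there are no differentials and the continuation maps are injective. So $a_\lambda$ is the number of chords of length less than $\lambda$.

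Now let $\xi$ range over the points of $(1/4-1/3)+\cO$ lying in a narrow open cone around $(1,\dots,1)$. Each such $\xi$ gives a chord, of length at most $n|\xi|$. The starting points of these chords lie in a small set that embeds in $\partial M$, so different $\xi$ give different chords. Counting lattice points in the cone gives $\liminf a_\lambda/\lambda^n>0$. \qed

\end{document}
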